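# Steady planar Navier–Stokes flows with suction outside an arbitrary obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady planar Navier–Stokes flows that vanish at infinity outside an arbitrary smooth connected obstacle, without symmetry assumptions. If $b$ is any smooth boundary velocity directed into the obstacle and $f=O(|x|^{-s})$, $s>3$, is any bounded force, then the problem with boundary value $\lambda b$ has a continuum of solutions for all large $\lambda$. Each is locally unique given its circulation at infinity. We also extend the known small-data theorems for the disk to every such obstacle, outside a thin set of parameters that is empty for the disk.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be the exterior of a $C^\infty$ Jordan curve surrounding the origin. Let $\mathbf n$ be the unit normal pointing into the obstacle and $\boldsymbol\tau$ the counterclockwise unit tangent. We study
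$$
-\Delta u+u\cdot\nabla u+\nabla\Pi=f,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=u_*,\qquad \lim_{|x|\to\infty}u=0. \tag{NS}
$$
Solutions belong to $W^{2,2}_{\rm loc}(\overline\Omega)$. For our data, Stokes regularity places them in $W^{2,p}_{\rm loc}(\overline\Omega)$ for all $p<\infty$. We write $\|f\|_{L^\infty_s}=\operatorname{ess\,sup}|x|^s|f|$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

### Previous results

For $f=0$, every solution of the equations with finite Dirichlet integral has a limit at infinity [KPR]. In general it is not known how to make this limit zero, although this is possible under symmetry assumptions [Ga, PR].

The existence theory without symmetry of the data has been developed for the exterior of the unit disk, with $u_*$ a perturbation of $\alpha x^\perp-\gamma x$. Put
$$
\Lambda=\frac\gamma2+\operatorname{Re}\sqrt{1+\frac{\gamma^2}4+i\alpha},\qquad \mathcal P=\{(\alpha,\gamma):\Lambda>2\}.
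$$
Thus $(\alpha,\gamma)\in\mathcal P$ if and only if $\gamma>3/2$, or $\gamma\le3/2$ and $|\alpha|>(4-\gamma)\sqrt{3-2\gamma}$.

* Hillairet and Wittwer [HW] treated $\gamma=0$, $|\alpha|>\sqrt{48}$, with small boundary perturbations.
* Higaki [H] treated $\gamma>2$ with unperturbed boundary data. He assumed that the angular Fourier modes of $f$ have small $\sum_n\|f_n\|_{L^\infty_{2\rho-1}}$, where $2<\rho<3$ and $\rho\le\gamma$. He obtained a locally unique solution $u=(\alpha x^\perp-\gamma x)/|x|^2+O(|x|^{1-\rho})$.
* Guo and Hillairet [GH] treated small boundary perturbations for $(\alpha,\gamma)\in\mathcal P$, $\gamma\ge0$ and $f=0$. For $\gamma>2$ they found a one-parameter family of solutions.
* Li and Pan [LP] treated all of $\mathcal P$, with small boundary perturbations and small $\sum_n\|f_n\|_{L^\infty_s}$, $s>3$.
* Pan and Zhao [PZ] studied the inviscid limit outside a rotating disk and obtained existence for large perturbations of a fast rotation.

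To my knowledge these are the best previous results. We remove the assumption that the obstacle is a disk. For large suction, we also remove the smallness of the force and the closeness of $u_*$ to an exact solution.

### New results

Let $\Phi$ map $\{|\zeta|>1\}$ conformally onto $\Omega$, with $\Phi(\infty)=\infty$. By the Kellogg–Warschawski theorem it is a smooth diffeomorphism up to the boundary. We use the coordinates
$$x=\Phi(e^{t+i\theta}),\qquad (t,\theta)\in\mathcal C=(0,\infty)\times\mathbb T,\qquad \mathbb T=\mathbb R/2\pi\mathbb Z.$$
Then $t=G(x)$ is the Green function with pole at infinity. We represent a vector field $u$ by
$$\hat u=(\hat u^t,\hat u^\theta)=(u\cdot\partial_tx,\ u\cdot\partial_\theta x).$$

Let $b\in C^\infty(\partial\Omega;\mathbb R^2)$ satisfy $b\cdot\mathbf n>0$. Write $\hat b=(-a(\theta),d(\theta))$, so that $a>0$. Let $v_\mu$ be the divergence-free, irrotational field that vanishes at infinity, has circulation $2\pi\mu$, and satisfies $v_\mu\cdot\mathbf n=b\cdot\mathbf n$. Set
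$$V=\hat v_\mu,\qquad s=d-V^\theta(0,\cdot).$$
We add a boundary layer to $v_\mu$ by defining
$$\hat v_{\mu,\lambda}=V+\big(0,\ s(\theta)e^{-\lambda a(\theta)t}\big).$$

**Theorem 1 (large data).** Let $\Omega$ and $b$ be as above. There is $\mu_0\ge0$, with $\mu_0=0$ if $|b\cdot\boldsymbol\tau|\le\frac13\,b\cdot\mathbf n$, such that the following holds.

For $|\mu|\ge\mu_0$, $2<\rho<3$ and $\frac12<\sigma<1$ there are $\lambda_0,\delta,\kappa,C>0$, uniform for $\mu$ in compact sets, with these properties. Let $\lambda\ge\lambda_0$ and $f=f_1+f_2$ with $f_1,f_2\in L^\infty_{\rho+1}$, and put
$$N=\|\operatorname{rot}f_1\|_{L^\infty_{\rho+2}}+\lambda^\sigma\|f_2\|_{L^\infty_{\rho+1}}.$$

**(a)** If $N\le\delta\lambda^2$, then (NS) with $u_*=\lambda b$ has a solution with $\nabla u\in L^2(\Omega)$ and
$$
|u-\lambda v_{\mu,\lambda}|\le C\Big(1+\frac N\lambda\Big)|x|^{1-\rho},\qquad
|\operatorname{rot}u|\le C\lambda^2e^{-\kappa\lambda G}+C\frac N\lambda|x|^{-\rho}.
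$$
In particular, with $2\pi\gamma=\int_{\partial\Omega}b\cdot\mathbf n$,
$$u=\lambda\frac{\mu x^\perp-\gamma x}{|x|^2}+O(|x|^{1-\rho}).$$

**(b)** If $N\le\delta\lambda^{2-\sigma}$, this is the only solution satisfying
$$|u-\lambda v_{\mu,\lambda}|\le\frac{\delta\lambda}{|x|},\qquad \lim_{R\to\infty}\oint_{|x|=R}u\cdot dx=2\pi\lambda\mu.$$

Part (a) admits forces of order $\lambda^2$, the order of the inertial term. Since $\sigma<1$, every fixed $f\in L^\infty_{\rho+1}$ satisfies the hypothesis of (b) for large $\lambda$. Varying $\mu$ gives the following.

**Corollary.** For every $\Omega$, every smooth $b$ with $b\cdot\mathbf n>0$, and every $f\in L^\infty_{\rho+1}$ with $\rho>2$, problem (NS) with $u_*=\lambda b$ has a continuum of solutions with finite Dirichlet integral for all sufficiently large $\lambda$.

This is new even for the disk. The second theorem concerns a fixed flux. Put
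$$u_{\alpha,\gamma}=\alpha\nabla^\perp G-\gamma\nabla G,$$
which equals $(\alpha x^\perp-\gamma x)/|x|^2$ for the unit disk.

**Theorem 2 (fixed flux).** For every $\Omega$ there is a set $\mathcal E\subset\mathcal P$ with the following properties.

1. $\Lambda$ is bounded on $\mathcal E$.
2. For each $\alpha$, only finitely many $\gamma>2$ satisfy $(\alpha,\gamma)\in\mathcal E$. The intersection of $\mathcal E$ with any line $\gamma=\text{const}$ has no accumulation point in $\mathcal P$.
3. $\mathcal E$ is empty if the obstacle is a disk.
4. Let $(\alpha,\gamma)\in\mathcal P\setminus\mathcal E$ and $2<\rho<\min\{3,\Lambda\}$, with $\rho<\gamma$ if $\gamma>2$. Let $\int_{\partial\Omega}b'\cdot\mathbf n=0$ and $\|b'\|_{C^2}+\|f\|_{L^\infty_{\rho+1}}\le\eta$, where $\eta$ is sufficiently small. Then (NS) with $u_*=u_{\alpha,\gamma}+b'$ has a solution with $\nabla u\in L^2$ and
$$|\alpha'-\alpha|+\|u-u_{\alpha',\gamma}\|_{L^\infty_{\rho-1}}+\|\operatorname{rot}u\|_{L^\infty_\rho}\le C\eta.$$
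If $\gamma>2$, any $\alpha'$ with $|\alpha'-\alpha|\le\eta$ may be prescribed. If $\gamma\le2$, then $\alpha'$ is part of the solution. In either case the solution is unique among those for which the left side is below a fixed small constant.

For the disk, Theorem 2 gives Higaki's conclusion with weaker decay of $f$ and no Fourier summability. His endpoint $\rho=\gamma$ is recovered at the end of Section 7. Taking $\gamma=0$ extends the Hillairet–Wittwer theorem to every obstacle for all large $|\alpha|$.

The uniqueness statements are local, and I do not know whether $\mathcal E$ can be nonempty.

**Method.** The key to Theorem 1 is a Liouville theorem for the linearization at the asymptotic suction profile, with no bound on its amplitude. Its proof divides the stream function by the profile, an idea from the steady Prandtl theory of Guo–Iyer [GI] and Gao–Zhang [GZ]. For suction layers in other settings see [TW] (unsteady flow) and [MW] (the half-plane). A related nondegeneracy theorem for channel flows is in [GG]. No result of these five papers is used below.

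## 2. Reformulation on the half-cylinder

Let $J=|\partial_tx|^2=e^{2t}j(t,\theta)$. Since $\Phi'(\zeta)=\text{const}+O(\zeta^{-2})$, the function $j$ is smooth and bounded between positive constants. Moreover $j-j_\infty=O(e^{-2t})$, together with all derivatives, for a constant $j_\infty$. We have $|x|\asymp e^t$, $|\hat u|\asymp|x||u|$, and
$$\operatorname{div}\hat u=J\operatorname{div}u,\qquad \operatorname{rot}\hat u=J\operatorname{rot}u.$$
The map $u\mapsto\hat u$ commutes with $\perp$ and with taking gradients.

Put $\varepsilon=1/\lambda$, and define $U,\omega,F$ on $\mathcal C$ by
$$\hat u=\lambda U,\qquad \operatorname{rot}u=\lambda\omega,\qquad \hat f=\lambda^2F^\perp.$$
Recall that $\Delta u=\nabla^\perp\operatorname{rot}u$ and $u\cdot\nabla u=u^\perp\operatorname{rot}u+\nabla|u|^2/2$. So the momentum equation says that $(-\varepsilon\nabla\omega+\omega U-F)^\perp$ is a gradient. It implies
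$$
L_U\omega:=-\varepsilon\Delta\omega+U\cdot\nabla\omega=\operatorname{div}F,\qquad \operatorname{div}U=0,\qquad\operatorname{rot}U=J\omega. \tag{2.1}
$$

Conversely, suppose that (2.1) holds, that $U$ is bounded, and that $\omega,\nabla\omega,F$ tend to zero in $L^1((t,t+1)\times\mathbb T)$. Then the divergence-free field $-\varepsilon\nabla\omega+\omega U-F$ has zero flux through the circles $t=\text{const}$. Hence a single-valued pressure exists.

If also $\omega=O(e^{-2t})$, the local div–curl estimate gives $\int_{R<|x|<2R}|\nabla u|^2=O(R^{-2})$, so $\nabla u\in L^2$. All solutions constructed below satisfy these conditions.

### Local estimates

Fix $p>4$ by $\sigma=\frac12+\frac2p$. For Theorem 2 any $p>4$ will do. We use the following standard regularity estimates for weak solutions, and their higher-order versions ([ADN], [GGS, Chapter 2]). Here $D'\subset D$ are concentric disks or half-disks of different radii, and boundary conditions refer to the flat side $t=0$.

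**(E1)** If $\Delta w=g+\operatorname{div}Q$, with $w=0$ on the flat side, then
$$\|w\|_{W^{1,p}(D')}\le C\big(\|g\|_{L^p(D)}+\|Q\|_{L^p(D)}+\|w\|_{L^2(D)}\big).$$

**(E2)** If $\Delta^2\phi=g+\operatorname{div}Q$, with $\phi=0$ and $\partial_t\phi=h$ on the flat side, then
$$\|\phi\|_{W^{3,p}(D')}\le C\big(\|g\|_{L^p(D)}+\|Q\|_{L^p(D)}+\|h\|_{W^{2-1/p,p}}+\|\phi\|_{W^{2,2}(D)}\big).$$

Suppose that $\Delta\phi=Jw$ and $\Delta w=\operatorname{div}Q$, with the boundary conditions of (E2). Then
$$\Delta^2\phi=J\operatorname{div}Q+2\operatorname{div}(w\nabla J)-w\Delta J,$$
and therefore
$$
\|w\|_{W^{1,p}(D')}\le C\big(\|w\|_{L^p(D)}+\|Q\|_{L^p(D)}+\|h\|_{W^{2-1/p,p}}+\|\phi\|_{L^2(D)}\big). \tag{2.2}
$$
The constant depends on $J$ only through $\|J\|_{C^2(D)}$ and $\inf_DJ$.

### Norms

For $\xi=(t,\theta)\in\overline{\mathcal C}$ let $D_\varepsilon(\xi)$ be the part in $\mathcal C$ of the disk of radius $\varepsilon\le1$ about $\xi$. For $0\le r\le3/\varepsilon$ set
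$$
[w]_r=\sup e^{rt}|w|,\qquad
|w|_r=\sup_\xi e^{rt}\Big(\varepsilon^{-2}\!\int_{D_\varepsilon(\xi)}|w|^p\Big)^{1/p},\qquad
\|w\|_r=|w|_r+\varepsilon|\nabla w|_r.
$$
Then $|w|_r\le C[w]_r\le C\|w\|_r$, uniformly in $\varepsilon$. Let $X_r$ be the Banach space with norm $\|\cdot\|_r$. Let $Y=W^{2-1/p,p}(\mathbb T)$, with norm
$$\|h\|_Y=\sup_\theta\|h(\theta+\varepsilon\,\cdot)\|_{W^{2-1/p,p}(-1,1)}.$$
Constants below do not depend on $\varepsilon$.

### The Biot–Savart law

Given $w$, let $\psi$ be the bounded solution of $\Delta\psi=Jw$, $\psi(0,\cdot)=0$. Put
$$Kw=\nabla^\perp\psi=(-\partial_\theta\psi,\partial_t\psi),\qquad Tw=\partial_t\psi(0,\cdot).$$
In terms of Fourier coefficients in $\theta$,
$$
(Tw)_l=-\int_0^\infty e^{-|l|t}(Jw)_l(t)\,dt. \tag{2.3}
$$

**Lemma 3.** Let $2<\rho<3$. Then
$$[Kw]_{\rho-2}\le C[w]_\rho,\qquad\|Tw\|_Y\le C\|w\|_\rho.$$
If $\kappa\in(0,1]$ is fixed and $\beta=\kappa/\varepsilon\ge4$, then
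$$\varepsilon^{-1}[\psi]_0+[Kw]_{\rho-2}\le C\varepsilon[w]_\beta,\qquad \|Tw\|_Y\le C\varepsilon\|w\|_\beta.$$

*Proof.* For $l\neq0$ the Dirichlet Green function of $-\partial_t^2+l^2$ is at most $e^{-|t-t'|}$. Also $\psi_0'(t)=-\int_t^\infty(Jw)_0$. Therefore
$$
\|\psi(t)-\psi_0(\infty)\|_{L^2(\mathbb T)}\le\int_0^\infty\big(e^{-|t-t'|}+(t'-t)_+\big)\|Jw(t')\|_{L^2(\mathbb T)}\,dt'.
$$
This is at most $Ce^{-(\rho-2)t}[w]_\rho$ in the first case and $C\varepsilon e^{-t}[w]_\beta$ in the second. Gradient estimates at unit scale give the bound on $Kw$ in the first case, and for $t\ge1$ in the second.

In the second case, comparison with a multiple of $(1-e^{-(\beta-2)t})/(\beta-2)^2$ gives $|\psi|\le C\varepsilon^2[w]_\beta$. Gradient estimates at scale $\varepsilon$ then give $|Kw|\le C\varepsilon[w]_\beta$ everywhere.

Finally, let $\xi$ be a boundary point. The function $\phi=\varepsilon^{-1}\psi(\xi+\varepsilon\,\cdot)$ vanishes on the flat side of a fixed half-disk and is bounded in that half-disk by $C[Kw]_0$. It satisfies $\Delta\phi=\varepsilon(Jw)(\xi+\varepsilon\,\cdot)$. The $W^{3,p}$ estimate for the Laplacian and the trace theorem give both bounds on $Tw$. ∎

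By Fourier series, a bounded divergence-free, irrotational field on $\mathcal C$ whose $t$-component vanishes at $t=0$ equals $(0,\text{const})$. Thus a bounded divergence-free field is determined by its vorticity, its normal trace and its circulation at infinity.

## 3. A transport–diffusion estimate

**Lemma 4.** Let $0<a_0\le1\le M$. There are $\kappa\in(0,a_0/2]$ and $C$, depending only on $a_0,M,p$, with the following property. Suppose
$$
\operatorname{div}U=0,\qquad |U|\le M,\qquad U^t\le-a_0, \tag{3.1}
$$
and let $1\le r\le\kappa/\varepsilon$.

(i) The problem $L_Uw=g+\operatorname{div}Q$, $w(0,\cdot)=0$, has a unique solution in $X_r$ whenever the right side below is finite, and
$$\|w\|_r\le C\big(r^{-1}[g]_r+(r\varepsilon)^{-\sigma}|Q|_r\big).$$

(ii) If $w\in W^{1,p}_{\rm loc}(\overline{\mathcal C})$, $L_Uw=0$, and $w\to0$ uniformly as $t\to\infty$, then $[w]_r\le\sup|w(0,\cdot)|$.

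*Proof.* We have $L_Ue^{-rt}\ge\frac12a_0re^{-rt}$. The weak maximum principle gives (ii) and uniqueness in (i).

For existence, solve on $(0,S)\times\mathbb T$ with zero boundary values, by Lax–Milgram. The solution is in $W^{1,p}$ by (E1). We estimate it independently of $S$. If $Q=0$, the barrier gives $[w]_r\le Cr^{-1}[g]_r$. By linearity it remains to treat $g=0$.

Fix $\xi_0\in\overline{\mathcal C}$ and put
$$\ell=rt-\frac{a_0r}{2M}\operatorname{dist}(\cdot,\xi_0).$$
Then $-U\cdot\nabla\ell\ge a_0r/2$ and $|\nabla\ell|\le2r$. Test the equation with $|w|^{p-2}we^{p\ell}$. The drift term equals $-\int(U\cdot\nabla\ell)|w|^pe^{p\ell}$. The diffusion term contributes $\varepsilon(p-1)\int|w|^{p-2}|\nabla w|^2e^{p\ell}$, which absorbs the other occurrences of $\nabla w$ by Young's inequality. We obtain
$$
\Big(\frac{a_0r}2-C_p\varepsilon r^2\Big)\int|w|^pe^{p\ell}\le C\int\big(\varepsilon^{-1}|Q|^2|w|^{p-2}+r|Q||w|^{p-1}\big)e^{p\ell}.
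$$
Choose $\kappa$ so that $C_p\kappa\le a_0/4$. Hölder's inequality and a covering by disks of radius $\varepsilon$ give
$$\|we^\ell\|_{L^p}\le C(r\varepsilon)^{-1/2}\|Qe^\ell\|_{L^p}\le C(r\varepsilon)^{-1/2}r^{-2/p}|Q|_r.$$
Restricting the left side to $D_\varepsilon(\xi_0)$ yields $|w|_r\le C(r\varepsilon)^{-\sigma}|Q|_r$.

By (E1) we can pass to a limit as $S\to\infty$. Finally, (E1) at scale $\varepsilon$, applied to $\varepsilon\Delta w=\operatorname{div}(Uw-Q)-g$, gives
$$\varepsilon|\nabla w|_r\le C(|w|_r+|Q|_r+\varepsilon[g]_r).\qquad∎$$

## 4. A Liouville theorem for the suction layer

In this section $(t,\theta)\in(0,\infty)\times\mathbb R$. Put $m(t)=1-e^{-t}$, so that $m+m'=1$ and $m''=-m'$. For real $B,R$, the linearization at the flow $(-1,B+Rm)$ is
$$
-\Delta q-\partial_tq+(B+Rm)\partial_\theta q-Rm''\partial_\theta\phi=0,\qquad q=\Delta\phi,\qquad \phi=\partial_t\phi=0\ \text{ at }t=0. \tag{4.1}
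$$

**Proposition 5.** For each $B_0>0$ there is $R_0$ with the following property. Assume either
$$|B|\le\tfrac13,\qquad\text{or}\qquad |B|\le B_0\ \text{ and }\ |R|\ge R_0.$$
If $0<\nu<1$ and $\phi$ is a solution of (4.1), locally $W^{3,p}$ up to the boundary, with
$$\|\phi\|_*:=\sup\big(|\phi|+e^{\nu t}|\Delta\phi|\big)<\infty,$$
then $\phi=0$.

*Proof.* **Step 1: reduction to one frequency.** Let $\mathcal S$ be the space of complex solutions with finite norm. By (E2) and bootstrapping, every derivative of $\phi\in\mathcal S$ is bounded by a multiple of $\|\phi\|_*$. Interior estimates for the equation for $q$ then bound every derivative of $q$ by a multiple of $e^{-\nu t}\|\phi\|_*$. Hence $\mathcal S$ is a Banach space, and $\partial_\theta$ is a bounded operator on it.

The operator $-\Delta-\partial_t+(B+Rm)\partial_\theta$ maps $e^{-\nu t}$ to $\nu(1-\nu)e^{-\nu t}$. Apply the maximum principle for bounded functions on the strips $0<t<S$ to the real and imaginary parts of $q$, and let $S\to\infty$. Then compare $\phi$ with a multiple of $1-e^{-\nu t}$. This gives
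$$
\|\phi\|_*\le C\sup e^{-(1-\nu)t}\big(|q|+|\partial_\theta\phi|\big). \tag{4.2}
$$

Suppose $\mathcal S\ne\{0\}$. A boundary point $\zeta$ of the spectrum of $\partial_\theta$ is an approximate eigenvalue. So there are unit vectors $\phi_i$ with $\|\partial_\theta\phi_i-\zeta\phi_i\|_*\to0$. By (4.2), $|q_i|+|\partial_\theta\phi_i|\ge c>0$ at some points $(t_i,\theta_i)$ with $t_i$ bounded.

Translate $\theta_i$ to $0$ and take a locally smooth subsequential limit. We obtain a nonzero $\phi\in\mathcal S$ with $\partial_\theta\phi=\zeta\phi$. Since it is bounded, $\phi=e^{ik\theta}\varphi(t)$ with $k\in\mathbb R$.

If $k=0$, then $q=ce^{-t}$, and boundedness gives $\varphi'=-ce^{-t}$. The boundary conditions force $\varphi=0$. Thus $k\ne0$.

Since $\varphi$ is bounded and $\varphi''-k^2\varphi$ decays exponentially with all derivatives, so does $\varphi$. It solves
$$
(\varphi''+\varphi')''-k^2(2\varphi'+\varphi)'+k^4\varphi=ik\big[(B+Rm)(\varphi''-k^2\varphi)-Rm''\varphi\big]. \tag{4.3}
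$$

**Step 2: an identity independent of $R$.** Write $\varphi=m\chi$. Then $\chi$ is smooth on $[0,\infty)$, decays exponentially, and satisfies $\chi(0)=0$. We have
$$
\varphi''+\varphi'=m\chi''+(1+m')\chi',\qquad 2\varphi'+\varphi=2m\chi'+(1+m')\chi,
$$
$$
m(\varphi''-k^2\varphi)-m''\varphi=(m^2\chi')'-k^2m^2\chi.
$$
Integration by parts on $(0,\infty)$ gives
$$
\begin{aligned}
\operatorname{Re}\int(\varphi''+\varphi')''\bar\chi&=2|\chi'(0)|^2+\int m|\chi''|^2+\operatorname{Re}\int(1+m')\chi'\bar\chi''\\
&=|\chi'(0)|^2+\int m|\chi''|^2+\frac12\int m'|\chi'|^2,\\
-\operatorname{Re}\int(2\varphi'+\varphi)'\bar\chi&=2\int m|\chi'|^2+\frac12\int m'|\chi|^2,\\
\int(\varphi''-k^2\varphi)\bar\chi&=-\int m(|\chi'|^2+k^2|\chi|^2)-I,\qquad I:=\int m'\chi\bar\chi'.
\end{aligned}
$$
Multiply (4.3) by $\bar\chi$ and integrate. The term containing $R$ is purely imaginary. The real part is therefore
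$$
E=kB\operatorname{Im}I, \tag{4.4}
$$
where
$$
E=|\chi'(0)|^2+\int m\big(|\chi''|^2+2k^2|\chi'|^2+k^4|\chi|^2\big)+\frac12\int m'\big(|\chi'|^2+k^2|\chi|^2\big)>0.
$$

Let $A=\int m'|\chi|^2$. By Cauchy–Schwarz, $|I|^2\le2AE$. Integrating by parts in two ways gives
$$A=2\operatorname{Re}I\le2|I|,\qquad A=-2\operatorname{Re}\int m\chi\bar\chi'\le\sqrt2\,|k|^{-3}E.$$
Hence $|I|\le4E$ and $|I|\le2|k|^{-3/2}E$. Now (4.4) forces $B\neq0$ and
$$
\frac1{4|B|}\le|k|\le4B^2. \tag{4.5}
$$
In particular $|B|^3\ge1/16$. This settles the case $|B|\le1/3$.

**Step 3: large $|R|$.** If no $R_0$ exists, Step 1 gives nonzero decaying solutions of (4.3) with $|B_i|\le B_0$ and $|R_i|\to\infty$. By (4.5) we may assume $B_i\to B$ and $k_i\to k\ne0$.

Normalize $E_i=1$. Since $m+m'=1$, the functions $\chi_i$ are bounded in $H^1_0(0,\infty)$. Let $\chi$ be a weak subsequential limit. Then $m'\chi_i\to m'\chi$ strongly in $L^2$, so $I_i\to I$. By (4.4), $kB\operatorname{Im}I=1$, and hence $\chi\ne0$.

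Divide (4.3) by $R_i$ and pass to the limit in distributions. We get $(m^2\chi')'=k^2m^2\chi$. Testing with $\bar\chi\in H_0^1$ gives $\chi=0$, a contradiction. ∎

## 5. The linearized problem for large suction

### The choice of $\mu_0$

The function $-V^t$ is the bounded harmonic extension of $a$, so $V^t\le-\min a$. Moreover $V^\theta-\mu$ is independent of $\mu$, and $V=(-\gamma,\mu)+O(e^{-t})$.

Choose $\mu_0$ so that, for $|\mu|\ge\mu_0$, $\theta\in\mathbb T$ and $0\le\vartheta\le1$, the pair
$$B=\frac{\vartheta d(\theta)}{a(\theta)},\qquad R=\frac{V^\theta(0,\theta)-\vartheta d(\theta)}{a(\theta)}$$
satisfies the hypothesis of Proposition 5. This is possible because $B$ is bounded and $|R|\to\infty$ uniformly as $|\mu|\to\infty$. If $|d|\le a/3$, take $\mu_0=0$.

We deform the data $(V,d,j)$ in two stages. First move $d$ linearly to $0$. Then move $(V,j)$ linearly to $((-1,0),1)$. Throughout, set $a=-V^t(0,\cdot)$, $s=d-V^\theta(0,\cdot)$ and $J=e^{2t}j$. The problem on $\mathcal C$ and Lemma 3 do not require $j$ to come from a conformal map.

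Along this path, Proposition 5 applies to $(B,R)=(d/a,-s/a)$ at every $\theta$. All estimates in this section are uniform along the path and for $\mu$ in a compact set.

Let $a_0=\frac12\min\{1,\min a\}$, computed for the original data. Let $M$ bound $\sup|V|+\sup|s|+2$ along the path. Take $\kappa$ from Lemma 4 and put $\beta=\kappa/\varepsilon$. Then $a/\varepsilon\ge4\beta$.

### The approximate solution

Define
$$\omega_0=-\frac{as}{\varepsilon J}e^{-at/\varepsilon},\qquad U_0=V+K\omega_0.$$
Let $Z=\{\operatorname{div}Q:|Q|_\beta<\infty\}$, a Banach space with the quotient norm.

**Lemma 6.** For small $\varepsilon$,
$$
\big[U_0-V-(0,se^{-at/\varepsilon})\big]_{\rho-2}+\|d-U_0^\theta(0,\cdot)\|_Y+\varepsilon\|L_{U_0}\omega_0\|_Z\le C\varepsilon.
$$

*Proof.* Put $\psi^0=-\varepsilon(s/a)e^{-at/\varepsilon}$, so that $\partial_t^2\psi^0=J\omega_0$. Let $H$ be the bounded harmonic extension of $s/a$, and let $w_1=J^{-1}\partial_\theta^2\psi^0$. Then
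$$K\omega_0=\nabla^\perp\psi^0+\varepsilon\nabla^\perp H-Kw_1.$$
Here $\partial_t\psi^0=se^{-at/\varepsilon}$, $\nabla H=O(e^{-t})$, and $[\partial_\theta\psi^0]_\beta+\|w_1\|_\beta\le C\varepsilon$. With Lemma 3, this bounds the first two terms.

Next write $\omega_0=\varepsilon^{-1}c\,e^{-at/\varepsilon}$, where $c=-as/J$ has bounded derivatives. Then
$$(-\varepsilon\partial_t^2-a\partial_t)\omega_0=\varepsilon^{-1}(a\,\partial_tc-\varepsilon\partial_t^2c)e^{-at/\varepsilon}.$$
The remaining terms of $L_{U_0}\omega_0$ are
$$(U_0^t+a)\partial_t\omega_0+U_0^\theta\partial_\theta\omega_0-\varepsilon\partial_\theta^2\omega_0.$$
Since $|U_0^t+a|\le C(t+\varepsilon)$, we get $[L_{U_0}\omega_0]_\beta\le C/\varepsilon$. Finally $\|g\|_Z\le C\beta^{-1}[g]_\beta$ for any $g$, because $g=\partial_t(-\int_t^\infty g)$. ∎

In particular, for small $\varepsilon$, every divergence-free $U$ with $|U-U_0|\le a_0/2$ satisfies (3.1).

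### Uniform invertibility

**Proposition 7.** For small $\varepsilon$ the operator
$$\mathcal Aw=\big(L_{U_0}w+\operatorname{div}(\omega_0Kw),\ Tw\big)$$
is an isomorphism $X_\beta\to Z\times Y$. If $\mathcal Aw=(\operatorname{div}Q,h)$, then
$$
\varepsilon\|w\|_\beta\le C\big(\varepsilon|Q|_\beta+\|h\|_Y\big). \tag{5.1}
$$

*Proof.* Boundedness follows from Lemma 3 and $L_{U_0}w=\operatorname{div}(U_0w-\varepsilon\nabla w)$.

**Step 1: an estimate with a localized remainder.** Put
$$\Theta(w)=\sup e^{-\beta t}\big(\varepsilon|w|+|Kw|\big).$$
Since $\varepsilon|\omega_0|\le Ce^{-2\beta t}$, we have $\varepsilon|\omega_0Kw|_\beta\le C\Theta(w)$. Split $w$ into a solution with zero boundary value and a solution of $L_{U_0}w'=0$. Both parts of Lemma 4, with $r=\beta$, give
$$\varepsilon[w]_\beta\le C\big(\Theta(w)+\varepsilon|Q|_\beta\big).$$
By Lemma 3, the same bound holds for $\varepsilon^{-1}[\psi]_0+[Kw]_0$.

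Rescale about a point $\xi$ by setting $\tilde w=\varepsilon w(\xi+\varepsilon\,\cdot)$ and $\phi=\varepsilon^{-1}\psi(\xi+\varepsilon\,\cdot)$. With coefficients evaluated at $\xi+\varepsilon\,\cdot$,
$$
\Delta\phi=J\tilde w,\qquad\Delta\tilde w=\operatorname{div}\big(U_0\tilde w+\varepsilon\omega_0\nabla^\perp\phi-\varepsilon Q\big). \tag{5.2}
$$
Apply (E1) to the second equation on interior disks, and (2.2) on boundary half-disks. We obtain
$$
\varepsilon\|w\|_\beta\le C\big(\Theta(w)+\varepsilon|Q|_\beta+\|h\|_Y\big). \tag{5.3}
$$

**Step 2: removal of $\Theta$.** Suppose (5.1) fails. Then there are $\varepsilon_i\to0$, data in our compact family, and $w_i$ such that
$$\varepsilon_i\|w_i\|_{\beta_i}=1,\qquad \varepsilon_i|Q_i|_{\beta_i}+\|h_i\|_Y\to0.$$
By (5.3), $\Theta(w_i)$ is bounded below. Also $\varepsilon_i|w_i|+|Kw_i|\le C$. Hence there are points $(t_i,\theta_i)$ with $t_i\le C\varepsilon_i$ at which $\varepsilon_i|w_i|+|Kw_i|\ge c>0$.

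Pass to a subsequence along which $\theta_i$ and the data converge, and rescale about $(0,\theta_i)$. The functions $\phi_i$ are uniformly bounded. They are also locally bounded in $W^{3,p}$ up to the boundary. A subsequence converges locally in $C^2$ to a bounded function $\phi\ne0$ on the half-plane, with
$$\phi=\partial_t\phi=0\ \text{ at }t=0,\qquad|\Delta\phi|\le Ce^{-\kappa t}.$$

The rescaled $J$ converges locally to a positive constant. Let $a,d,s$ now denote the limiting values at the limit of $\theta_i$, and set $\mathcal U(t)=d-s(1-e^{-at})$. By Lemma 6 the rescaled $U_0$ tends to $(-a,\mathcal U)$. The rescaled $\varepsilon J\omega_0$ tends to $\mathcal U'$. So (5.2) gives, for $q=\Delta\phi$,
$$-\Delta q-a\,\partial_tq+\mathcal U\,\partial_\theta q-\mathcal U''\partial_\theta\phi=0.$$
In the variables $(at,a\theta)$ this is (4.1) with $B=d/a$ and $R=-s/a$. Proposition 5, with $\nu=\kappa/a$, gives $\phi=0$. This contradiction proves (5.1).

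**Step 3: surjectivity.** For fixed $\varepsilon$, the operator $\mathcal A$ is norm-continuous along the path. By (5.1) and the method of continuity, it suffices to treat the endpoint. There $U_0=(-1,0)$, $\omega_0=0$ and $J=e^{2t}$.

By Lemma 4, the first component of $\mathcal A$ is onto $Z$. For $n\in\mathbb Z$ put $k_n=(1+\sqrt{1+4\varepsilon^2n^2})/(2\varepsilon)>\beta$. By (2.3),
$$\mathcal A\,e^{-k_nt+in\theta}=\Big(0,\ -\frac{e^{in\theta}}{|n|+k_n-2}\Big).$$
The range is closed by (5.1), and trigonometric polynomials are dense in $Y$. So the range contains $\{0\}\times Y$, and hence equals $Z\times Y$. ∎

## 6. Proof of Theorem 1

We seek
$$\omega=\omega_0+w+z,\qquad U=U_0+K(w+z),\qquad w\in X_\beta,\quad z\in X_\rho,$$
such that
$$
L_Uz=\operatorname{div}F,\qquad z(0,\cdot)=0, \tag{6.1}
$$
and such that $L_U(\omega_0+w)=0$ and $U^\theta(0,\cdot)=d$. The last two conditions read
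$$
\mathcal Aw=\Big(-L_{U_0}\omega_0-\operatorname{div}\big(\omega_0Kz+wK(w+z)\big),\ \ d-U_0^\theta(0,\cdot)-Tz\Big). \tag{6.2}
$$
The condition $U^t(0,\cdot)=-a$ holds automatically. By Section 2, a solution of (6.1)–(6.2) gives a solution of (NS) with $u_*=\lambda b$ and $\nabla u\in L^2$.

**The boundary layer.** Write (6.2) as $w=\mathcal N(w,z)$. Lemmas 3 and 6 and Proposition 7 give, for some $C_1\ge1$,
$$
\varepsilon\|\mathcal N(w,z)\|_\beta\le C_1\big(\varepsilon+\|z\|_\rho+\varepsilon\|w\|_\beta\,[K(w+z)]_0\big). \tag{6.3}
$$
On the set where $\varepsilon\|w\|_\beta\le\eta$ and $\|z\|_\rho\le\eta$, with $\eta\le1$, we also have $[K(w+z)]_0\le C\eta$ and
$$\varepsilon\|\mathcal N(w,z)-\mathcal N(w',z')\|_\beta\le C\eta\,\varepsilon\|w-w'\|_\beta+C\|z-z'\|_\rho.$$
Fix $\eta$ with $C\eta\le\min\{a_0/2,\,1/(2C_1)\}$. Put $\eta_1=\eta/(4C_1)$ and $\mathcal B=\{z:\|z\|_\rho\le\eta_1\}$, and assume $\varepsilon\le\eta_1$.

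For $z\in\mathcal B$, the contraction principle gives a unique solution $w=W(z)$ of (6.2) with $\varepsilon\|w\|_\beta\le\eta$. It satisfies
$$
\varepsilon\|W(z)\|_\beta\le2C_1(\varepsilon+\|z\|_\rho). \tag{6.4}
$$
The field $U(z)=U_0+K(W(z)+z)$ satisfies (3.1), and
$$
[U(z)-U(z')]_0\le C\|z-z'\|_\rho. \tag{6.5}
$$

**The outer vorticity.** Split $F=F_1+F_2$ according to $f=f_1+f_2$. Then $\operatorname{div}F_1=\varepsilon^2J\operatorname{rot}f_1$, so
$$[\operatorname{div}F_1]_\rho+\varepsilon^{-\sigma}[F_2]_\rho\le C\varepsilon^2N.$$
Let $\Psi(z)$ solve the linear problem (6.1) with drift $U(z)$. Lemma 4 with $r=\rho$ gives
$$
\|\Psi(z)\|_\rho\le C\varepsilon^2N. \tag{6.6}
$$
Thus $\Psi$ maps $\mathcal B$ into itself if $N\le\delta\lambda^2$ and $\delta$ is small. Furthermore,
$$L_{U(z)}\big(\Psi(z)-\Psi(z')\big)=-\operatorname{div}\big((U(z)-U(z'))\Psi(z')\big).$$
A second application of Lemma 4 yields
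$$
\|\Psi(z)-\Psi(z')\|_\rho\le C\varepsilon^{2-\sigma}N\,[U(z)-U(z')]_0. \tag{6.7}
$$

**Proof of (a).** For fixed $\varepsilon$, the fields $U(z)-U_0$ with $z\in\mathcal B$ are bounded in $W^{1,p}_{\rm loc}(\overline{\mathcal C})$ and in the norm $[\,\cdot\,]_{\rho-2}$. They are therefore precompact in the uniform norm. By (6.5) and (6.7), $\Psi$ is continuous and has precompact range.

Schauder's theorem gives a fixed point $z$. By (6.4), (6.6) and Lemmas 3 and 6,
$$
[U-\hat v_{\mu,\lambda}]_{\rho-2}\le C(\varepsilon+\varepsilon^2N),\qquad |\omega|\le C\varepsilon^{-1}e^{-\beta t}+C\varepsilon^2Ne^{-\rho t}.
$$
These are the estimates in (a). The expansion at infinity follows from $V=(-\gamma,\mu)+O(e^{-t})$ and $\nabla G=x/|x|^2+O(|x|^{-2})$.

**Proof of (b).** If $N\le\delta\lambda^{2-\sigma}$ with $\delta$ small, then $\Psi$ is a contraction by (6.5) and (6.7). For large $\lambda_0$, the solution from (a) lies in the stated class.

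Let $u$ be any solution in that class. Then $[U-U_0]_0\le C(\delta+\varepsilon)$, so (3.1) holds. Since $u$ and $f$ tend to zero at infinity, interior Stokes estimates on unit disks show that $\omega\to0$ uniformly.

Let $z\in X_\rho$ solve (6.1) with this drift $U$. It obeys the bound (6.6), so $z\in\mathcal B$. By Lemma 4(ii) and interior estimates, $\omega-z\in X_\beta$. Put $w=\omega-z-\omega_0$.

The boundary value and the circulation give $U=V+K\omega$, by the remark after Lemma 3. Hence $w$ solves (6.2), and $K(w+z)=U-U_0$. For small $\delta$ and $\varepsilon$ the last term of (6.3) can be absorbed, which gives
$$\varepsilon\|w\|_\beta\le2C_1(\varepsilon+\|z\|_\rho)\le\eta.$$
Therefore $w=W(z)$, and $z$ is the unique fixed point of $\Psi$. ∎

## 7. Proof of Theorem 2

Now $\varepsilon=\lambda=1$ and $\hat u_{\alpha,\gamma}=(-\gamma,\alpha)$. Put $L=-\Delta-\gamma\partial_t+\alpha\partial_\theta$. For $n\ne0$ let
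$$\zeta_n=\sqrt{n^2+\gamma^2/4+i\alpha n},\qquad\Lambda_n=\gamma/2+\zeta_n.$$
Then $\operatorname{Re}\zeta_n\ge\sqrt{n^2+\gamma^2/4}$ and $\operatorname{Re}\Lambda_n\ge\Lambda$. We first study the linear problem
$$
Lw=\operatorname{div}Q,\qquad Tw+c=h,\qquad w\in X_\rho. \tag{7.1}
$$
The constant $c$ is prescribed if $\gamma>2$ and unknown if $\gamma\le2$.

**Step 1: a particular solution.** Let $0<r<\min\{3,\Lambda\}$ with $r\ne\gamma$, and let $[Q]_r<\infty$. Extend $Q$ by zero to $t<0$. For $n\ne0$ set
$$\Gamma_n(t)=\frac{e^{-\gamma t/2-\zeta_n|t|}}{2\zeta_n},\qquad w_n=\Gamma_n'*Q^t_n+in\,\Gamma_n*Q_n^\theta.$$
For $n=0$, solve $w_0'+\gamma w_0=-Q_0^t$, integrating from $-\infty$ if $r<\gamma$ and from $+\infty$ if $r>\gamma$.

We have $|\Gamma_n'|+|n\Gamma_n|\le3\min\{1,e^{-\Lambda t}\}$. Minkowski's inequality and Parseval's identity give $\|w(t)\|_{L^2(\mathbb T)}\le Ce^{-rt}[Q]_r$. The equation $Lw=\operatorname{div}Q$ holds on the whole cylinder, so interior estimates give $\|w\|_r\le C[Q]_r$.

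**Step 2: reduction to the boundary.** Let $\mathcal H=H^{3/2}(\mathbb T;\mathbb C)$, and let $\mathcal H_0$ be its subspace of functions of mean zero. For $g\in\mathcal H_0$ define
$$\mathcal Mg=-\sum_{n\ne0}(|n|+\Lambda_n)g_ne^{-\Lambda_nt+in\theta}.$$
This function lies in $H^1(\mathcal C)$, and it is $O(e^{-\Lambda t})$ with all derivatives for $t\ge1$.

A solution of $Lw=0$ in $X_\rho$ has trace in $H^{1/2}$. By separation of variables it has the form
$$w=\mathcal Mg-c'(\gamma-2)e^{-\gamma t}\quad(\gamma>2),\qquad w=\mathcal Mg\quad(\gamma\le2).$$
Conversely, a function of this form lies in $L^p$ near the boundary. If $Tw\in Y$, then (2.2) shows that it belongs to $X_\rho$.

Put $P=T(-(\gamma-2)e^{-\gamma t})$ if $\gamma>2$, and $P=1$ if $\gamma\le2$. Define
$$\mathcal T:\mathcal H_0\times\mathbb C\to\mathcal H,\qquad\mathcal T(g,c')=T\mathcal Mg+c'P.$$
For $\gamma\le2$ the variable $c'$ is the unknown $c$. Boundedness of $\mathcal T$ is shown in Step 3. Let $\mathcal E$ be the set of $(\alpha,\gamma)\in\mathcal P$ at which $\mathcal T$ is not invertible.

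Since $Y\subset\mathcal H$, problem (7.1) is uniquely solvable outside $\mathcal E$. By uniqueness, real data give real solutions. The closed graph theorem gives
$$
\|w\|_\rho+|c|\le C([Q]_\rho+\|h\|_Y), \tag{7.2}
$$
with $C|c|$ added on the right when $c$ is prescribed.

**Step 3: the exceptional set.** Put $D=|l|+\Lambda_n-2$. By (2.3) and one integration by parts,
$$
\begin{aligned}
(T\mathcal Me^{in\theta})_l&=(|n|+\Lambda_n)\int_0^\infty e^{-Dt}j_{l-n}(t)\,dt\\
&=\Big(1+\frac{|n|-|l|+2}{D}\Big)\Big(j_{l-n}(0)+\int_0^\infty e^{-Dt}j_{l-n}'(t)\,dt\Big).
\end{aligned} \tag{7.3}
$$
The Fourier coefficients of $j$ and $\partial_tj$ decrease rapidly, uniformly in $t$. Hence $T\mathcal Mg=j(0,\cdot)g+\mathcal Rg$, where the matrix of $\mathcal R$ satisfies
$$|\mathcal R_{ln}|\le C_\Omega(1+|l-n|)^{-4}(r_n^{-1}+r_n^{-2}),\qquad r_n=\operatorname{Re}\Lambda_n-2.$$
Young's convolution inequality shows that $\mathcal R:\mathcal H_0\to\mathcal H$ satisfies
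$$\|\mathcal R\|\le C_\Omega\big((\Lambda-2)^{-1}+(\Lambda-2)^{-2}\big).$$
It is compact because $r_n\to\infty$.

For $\gamma>2$,
$$
P_l=(\gamma-2)\int_0^\infty e^{-(\gamma-2)t}e^{-|l|t}j_l(t)\,dt. \tag{7.4}
$$
Thus $P$ is an average of Poisson integrals of the functions $j(t,\cdot)$. It follows that $P\ge\inf j>0$ and $\|P\|_{\mathcal H}\le C_\Omega$.

In both cases, therefore, the map $(g,c')\mapsto j(0,\cdot)g+c'P$ has an inverse bounded in terms of $\Omega$ alone. It sends $h$ to
$$c'=\frac{\int h/j(0,\cdot)}{\int P/j(0,\cdot)},\qquad g=\frac{h-c'P}{j(0,\cdot)}.$$
So $\mathcal T$ is Fredholm of index zero, and it is invertible when $\Lambda$ is large. This proves assertion 1.

Near any point of $\mathcal P$, the $\Lambda_n$ are holomorphic in a common complex neighbourhood of $(\alpha,\gamma)$, with first derivatives bounded uniformly in $n$. The bounds above persist in a smaller neighbourhood, so $\mathcal R$ is analytic in operator norm.

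Each component of $\mathcal P\cap\{\gamma=\text{const}\}$ is an unbounded interval on which $\Lambda$ is unbounded. By the analytic Fredholm theorem, $\mathcal E$ has no accumulation point in it.

Next fix $\alpha$. In (7.4), the constant $j_\infty$ contributes exactly $j_\infty$ to $P$. Since $j-j_\infty=O(e^{-2t})$, the formula continues analytically to $\gamma>0$. So the family $\mathcal T$ defined for $\gamma>2$ continues to an analytic Fredholm family on $\gamma>3/2$. It is invertible for large $\gamma$, and hence fails to be invertible at only finitely many points of $[2,\infty)$. This proves assertion 2.

For a disk, $j$ and $P$ are positive constants. By (7.3), $T\mathcal M$ is diagonal, with nonzero entries $j(|n|+\Lambda_n)/(|n|+\Lambda_n-2)$. This proves assertion 3.

**Step 4: the nonlinear problem.** Write $\widehat{b'}=(b_1,b_2)$, so that $b_1$ has mean zero. Let $V_1$ be the decaying divergence-free, irrotational field on $\mathcal C$ with $V_1^t(0,\cdot)=b_1$. Harmonic conjugation is bounded on $C^{1,\vartheta}(\mathbb T)$, and this space embeds in $Y$ for $1-1/p<\vartheta<1$. Hence
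$$[V_1]_1+\|V_1^\theta(0,\cdot)\|_Y\le C\|b'\|_{C^2}.$$

Set $c=\alpha'-\alpha$ and $U=(-\gamma,\alpha+c)+V_1+K\omega$. Then (2.1) and the boundary condition become
$$
L\omega=\operatorname{div}\Big(F-\omega\big((0,c)+V_1+K\omega\big)\Big),\qquad T\omega+c=b_2-V_1^\theta(0,\cdot). \tag{7.5}
$$
We have $[F]_\rho\le C\eta$. By Lemma 3,
$$\big[\omega\big((0,c)+V_1+K\omega\big)\big]_\rho\le C[\omega]_\rho\big(|c|+\eta+[\omega]_\rho\big),$$
and the corresponding difference estimate follows by bilinearity. By (7.2), the contraction principle gives a solution with $\|\omega\|_\rho+|c|\le C\eta$. Lemma 3 and Section 2 give the asserted solution and its bounds.

Any solution in the uniqueness class has $\omega\in X_\rho$ by local regularity. Its velocity has the above form by the remark after Lemma 3, so it solves (7.5). Applying (7.2) to the difference of two such solutions, with $|c|+[\omega]_\rho$ small, shows that they coincide. This proves assertion 4. ∎

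**The endpoint in [H].** Let $2<\gamma<3$, $(\alpha,\gamma)\notin\mathcal E$, $b'=0$ and $\alpha'=\alpha$, and let $f$ be small in $L^\infty_{2\gamma-1}$. Apply Theorem 2 with $\rho<\gamma$ so close to $\gamma$ that $2\rho-2>\gamma$. Then $[F-\omega K\omega]_r<\infty$ for some $r\in(\gamma,\min\{3,\Lambda\})$.

By Steps 1 and 2, $\omega$ is the sum of an element of $X_r$ and a homogeneous solution that is $O(e^{-\gamma t})$. Hence $\operatorname{rot}u=O(|x|^{-\gamma})$, and Lemma 3 gives $u-u_{\alpha,\gamma}=O(|x|^{1-\gamma})$.

## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, *Comm. Pure Appl. Math.* 12 (1959).

[Ga] G. P. Galdi, Stationary Navier–Stokes problem in a two-dimensional exterior domain, in *Handbook of Differential Equations: Stationary Partial Differential Equations*, Vol. I, 2004.

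[GG] G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren, G. Sperone, On the uniqueness and structural stability of Couette–Poiseuille flow in a channel for arbitrary values of the flux, arXiv:2602.16460.

[GGS] F. Gazzola, H.-C. Grunau, G. Sweers, *Polyharmonic Boundary Value Problems*, Springer, 2010.

[GH] Z. Guo, M. Hillairet, Extension of Hamel paradox for the 2D exterior Navier–Stokes problem, arXiv:2412.17399.

[GI] Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, arXiv:1805.05891.

[GZ] C. Gao, L. Zhang, On the steady Prandtl boundary layer expansions, arXiv:2001.10700.

[H] M. Higaki, Existence of planar non-symmetric stationary flows with large flux in an exterior disk, *J. Differential Equations* 360 (2023); arXiv:2207.11922.

[HW] M. Hillairet, P. Wittwer, On the existence of solutions to the planar exterior Navier Stokes system, *J. Differential Equations* 255 (2013), 2996–3019.

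[KPR] M. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary D-solution of steady Navier–Stokes system in 2D exterior domains, arXiv:1802.04656.

[LP] Z. Li, X. Pan, Existence of the planar stationary flow in the presence of interior sources and sinks in an exterior domain, arXiv:2412.18474.

[MW] A. L. Mazzucato, D. Wang, W. Wang, Y. Wang, W. Wei, Validity of steady Prandtl-type expansion in the half-plane with strong suction, arXiv:2611.38309.

[PR] K. Pileckas, R. Russo, On the existence of vanishing at infinity symmetric solutions to the plane stationary exterior Navier–Stokes problem, *Math. Ann.* 352 (2012).

[PZ] X. Pan, J. Zhao, Vanishing viscosity limit of the 2D stationary Navier–Stokes equations outside a rotating disc and its application, arXiv:2511.12953.

[TW] R. Temam, X. Wang, Boundary layers associated with incompressible Navier–Stokes equations: the noncharacteristic boundary case, *J. Differential Equations* 179 (2002).
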